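# Rigidity of circle maps with a flat interval

Claude

*Autonomous unpublished manuscript*

## §1. Introduction.

In one-dimensional dynamics one expects the combinatorics and the critical exponent to determine the small scale geometry of a minimal Cantor set, as long as this geometry is bounded. We prove this for circle maps with a flat interval. They arise as return maps of Cherry flows on the torus [MMMS]. The exponent is then the ratio of the eigenvalues at a saddle, so it has no reason to be an integer.

A *flat map of exponent* $\ell$ is a continuous non-decreasing degree one map $f$ of the circle $\mathbf T$ with the following properties.

- It collapses a closed arc $U$ to a point $c$.
- It takes $\mathbf T\setminus U$ onto $\mathbf T\setminus\{c\}$ by a $C^3$ diffeomorphism.
- On the outer side of each endpoint of $U$ we have $|f(x)-c|=|\phi(x)|^\ell$, where $\phi$ is a $C^3$ diffeomorphism up to that endpoint.

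For an irrational rotation number, removing all preimages of $\operatorname{int}U$ leaves the non-wandering Cantor set $\Omega_f$.

Graczyk, Jonker, Świątek, Tangerman and Veerman [GJSTV] found a phase transition (see also [P1]). The geometry of $\Omega_f$ degenerates for $\ell\le2$, while it is bounded for $\ell>2$ and rotation numbers of bounded type. On the degenerate side, Martens and Palmisano [MP] treated the golden mean with $1<\ell<2$, and showed that the topological class splits into a continuum of smooth classes. On the bounded side, Palmisano [P2] proved that the conjugacy is quasi-symmetric. As far as we know, its smoothness has remained open for every $\ell>2$, integer or not. Our goal is the following result (Theorems I and II).

*Let $\ell>2$ be any real number. If two flat maps of exponent $\ell$ have the same irrational rotation number of bounded type, then their renormalizations approach each other exponentially fast, and the maps are $C^{1+\gamma}$ conjugate on their non-wandering sets.*

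The guiding idea comes from Lyubich's work on Fibonacci maps [L]. There the geometry near the critical point is governed by a contracting Thurston pull-back for the pure power, and the rest of the map contributes errors with a finite sum.

For a non-integer power there is no holomorphic branched covering to contract the Teichmüller metric. We use instead the Weil–Petersson norm of an infinitesimal deformation, that is, its $H^{3/2}$ norm [NV]. In logarithmic coordinates the pull-back by the pure power is explicit. For $\ell>2$ it decreases the squared norm by an amount which sees all scales at once (§4). A pull-back argument shows that the rest of the map restores only a bounded amount (§5). So a deformation cannot persist through many scales.

**Remark 1.** By [MP], the result fails for $1<\ell<2$. We do not treat rotation numbers of unbounded type.

**Remark 2.** The bounds of §2 are essentially those of [GJSTV], and rest on the classical shortest interval argument. We prove them because we need them uniformly for periodic approximations.

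Throughout, $\alpha=1/\ell<1/2$. The letters $C$ and $\theta<1$ denote positive constants which may change from line to line. They depend only on the two maps being compared.

## §2. Renormalization and real bounds.

**Gap maps.** Let an interval $K$ be divided by a point $c$ into a left part $K^-$ and a right part $K^+$, and let $G\Subset\operatorname{int}K$ be an open interval. A *gap map* $L$ takes $K^+$ increasingly onto the left component of $K\setminus G$, and $K^-$ onto the right one, by
$$L(x)=A^\pm(|x-c|^\alpha),$$
where $A^\pm$ are $C^3$ diffeomorphisms. If $c$ is interior to a component of $K\setminus G$, the first return to that component is a gap map with gap $L(G)$. We call this renormalization step *left* or *right*, according to the component.

The inverse $L=f^{-1}$ of a flat map is a gap map on $K_0=\mathbf T\setminus\operatorname{int}U$. Denote its renormalizations by $L_n$, their intervals by $K_n$, and their gaps by $G_n$. We have $L_n=L^{h_n^\pm}$ on $K_n^\pm$. The intervals $L^jK_n^\pm$, $1\le j\le h_n^\pm$, are the floors of two towers, and are called the *pieces of level* $n$.

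Call $L^j(\operatorname{int}U)$ the *gap of index* $j$, and put $Q_n=h_n^++h_n^-$. The pieces of level $n$ are the components of the complement of the gaps of index less than $Q_n$, and $G_n$ has index $Q_n-1$. Each step splits every floor of one tower by a new gap.

The sequence of steps is the subtractive Euclidean algorithm for the rotation number. Bounded type means that the runs of equal steps have bounded length. Then $h_n^+\asymp h_n^-$, and every piece is split within a bounded number of steps.

**A path of periodic maps.** Let $f,g$ be the maps to be compared. After a smooth change of coordinate they have the same $U$. Fix a smooth diffeomorphism $R$ of $(0,1)$ equal to $t^\alpha$ near $0$ and to $1-(1-t)^\alpha$ near $1$. The inverses of $f$ and $g$ have the form $B_i(R(x-c_i))$, with $C^3$ diffeomorphisms $B_0,B_1:[0,1]\to K_0$. Let $f_{s,c}$ be the flat map defined by $(1-s)B_0+sB_1$ and $c$.

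Let $m$ be the midpoint of $U$, and let $p/q$ be a convergent of the rotation number. The lift of $f^q_{s,c}(m)$ has derivative at least $1$ in $c$. So there is a unique $c=c(s)$ making $m$ periodic with rotation number $p/q$. By implicit differentiation, $-dc/ds$ is a weighted mean of values of $\partial_sf_{s,c}$, hence is bounded.

An irrational rotation number is attained only once in a family of translates. Therefore, as $q\to\infty$, our path converges uniformly to a path from $f$ to $g$ with constant rotation number.

Until §6 we work with the periodic maps, and *all constants are independent of $s$ and of large $q$*. Such a map is renormalizable until the level $N$ at which $Q_N=q$. Let $m_n\in G_n$ be the preimage of $m$, so that $m_N=c$. For bounded $n$ the estimates of this section follow by compactness.

**Space.** An arc $M\subset T$ has *definite space* in $T$ if both components of $T\setminus M$ have length at least $|M|/C$. We use the cross-ratio inequality and the Koebe principle [MS, Ch. IV] in the following form. Suppose that $M$ has definite space in $T$, and that the arcs $L^jT$, $j<k$, avoid $c$ and have bounded intersection multiplicity. Then $L^kM$ has definite space in $L^kT$, and $L^k$ has bounded distortion on $M$.

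The conclusion about space remains true if we only require that $c$ is never interior to $L^jM$. Indeed, $c$ belongs to boundedly many of the arcs $L^jT$. At each such moment one side acquires all of $U$, and the other side keeps definite space because a root is quasi-symmetric.

Call the number of points of the periodic orbit in an arc its *mass*. By bounded type, any $k\le q$ consecutive iterates in this orbit cut the circle into arcs of mass $\asymp q/k$. Hence, if $T$ has mass at most $w$, the arcs $L^jT$, $j<k$, have multiplicity $O(1+wk/q)$.

**Lemma 1.** *For $1\le w\le q/C$ there is an arc $M\ni c$ which has mass greater than $w$ on each side of $c$, and has definite space in an arc of mass $O(w)$.*

**Proof.** Take $k\approx q/(C_1w)$ with $C_1$ large. Cut the circle at the points $L^jm$, $0\le j<k$. The shortest of the resulting arcs, $M_0$, has definite space in its union with its two neighbors.

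Since its mass is $\asymp q/k$, there is a first $i=O(k)$ with $c\in M=L^iM_0$. The space pulls back to $M$. The point $c$ and the endpoints of $M$ are distinct members of a string of $O(k)$ consecutive iterates. So each side of $M$ has mass at least $q/(Ck)$, which exceeds $w$ if $C_1$ is large. ∎

**Lemma 2.** *Each component $I$ of $K_n\setminus G_n$ satisfies $|I|\le C\operatorname{dist}(I,m_n)$. In particular, $|G_n|\asymp|K_n|$.*

**Proof.** Since the towers have comparable heights, $I$ has mass $O(q/Q_n)$. Put $k=Q_n-1$. The map $f^k$ is injective on $I$ and takes it to an arc $M$ adjacent to $U$. Thus $fM$ has $c$ as an endpoint.

By Lemma 1, $fM$ has definite space on its outer side within an arc of mass $O(q/Q_n)$, and so does $M$. On the other side of $M$ we take the half of $U$ ending at $m$. Pulling this space back by $L^k$ gives the claim. ∎

**Lemma 3.**

(a) *The pieces of level $n$ inside a piece $I$ of level $k\le n$ have total length at most $C\theta^{n-k}|I|$.*

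(b) *After affine rescaling of domain and range, the maps from a floor to a higher floor are bounded in $C^3$, together with their inverses. The same holds for the maps $y\mapsto L^j(c\pm y^\ell)$ from $[0,|K_n^\pm|^\alpha]$ onto the floors.*

(c) *From some level $n_0$ on, the Schwarzian derivative satisfies $SL_n\ge 1/(C|K_n|^2)$.*

**Proof.** The first floor $LK_n^\pm$ lies between $U$ and the image of a gap adjacent to $K_n$. By Lemma 2 this is definite space. The images of these gaps avoid $c$ until the top of the tower, so the maps in (b) have bounded distortion. Hence each splitting removes a definite part of a piece, and (a) follows.

A floor $I$ below the top lies, for some $k<n$, in the component of $K_k\setminus G_k$ which does not contain $c$. Its distance to $c$ is then at least $|G_k|\asymp|K_k|$. By (a), the sum of $|I|/\operatorname{dist}(I,c)$ over these floors is bounded. The rescaled map $L|I$ is $O(|I|/\operatorname{dist}(I,c))$-close to the identity in $C^3$. This gives (b).

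Since $SL\ge-C$, the rescaled $A_n^\pm$ have Schwarzian at least $-C\sum|I|^2\ge-C\theta^n$. The root contributes $(1-\alpha^2)/(2(x-c)^2)$, which dominates for large $n$. ∎

**Lemma 4.** *The intervals $K_n^\pm$, the components of $K_n\setminus G_n$, and the components of $G_n\setminus\{m_n\}$ all have length $\asymp|K_n|$.*

**Proof.** Let $e^{-a_n}$ and $e^{-b_n}$ be the relative lengths of the left and right components of $K_n\setminus G_n$. For a left step, bounded distortion gives
$$b_{n+1}\le b_n+C,\qquad a_{n+1}\le\alpha(a_n+D)+C,\qquad D=\log\frac{|K_{n+1}|}{|K_{n+1}^+|}.$$
Right steps are symmetric. If the next step is left, then $K^+_{n+1}\supset G_{n+1}$ and $D\le C$. If $r$ right steps follow, and then a left one, then $D\le b_{n+1}+\dots+b_{n+r}+C$.

Let $r_i$ be the length of the $i$-th run. Let $y_i$ be the value at its start of $a$ for a left run, or of $b$ for a right run. Put $\beta=\alpha/(1-\alpha)$, and note that $\beta<1$ because $\ell>2$. As long as run $i+2$ exists, the above inequalities give
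$$y_{i+2}\le\alpha^{r_i}y_i+\beta(1-\alpha^{r_{i+1}})y_{i+1}+C.$$
Thus $\Phi_i=y_{i+1}+\alpha^{r_i}y_i$ satisfies $\Phi_{i+1}\le\Phi_i-\kappa y_{i+1}+C$, with $\kappa=(1-\beta)(1-\alpha)$. Applying this twice, and using $y_i+y_{i+1}\ge\Phi_i\ge\Phi_{i+1}-C$, we get
$$(1+\kappa)\Phi_{i+1}\le\Phi_{i-1}+C.$$
So all the $y_i$ are bounded.

It remains to consider the end of the sequence. Suppose the last run is a right one. Then $b_n$ is bounded along it for $n<N$. At the left step preceding this run, $D\le b_N+C$. So $a_n\le\alpha b_N+C$ along the run, including $n=N$. The last step gives $b_N\le\alpha a_N+C$. Hence all $a_n$ and $b_n$ are bounded.

Each $K_n^\pm$ contains a component of $K_k\setminus G_k$ with $k=n+O(1)$. The last assertion follows from Lemma 2. ∎

In particular $|K_{n+1}|/|K_n|$ stays away from $0$ and $1$, and $|x-c|\asymp|K_n|$ for $x\in K_n\setminus K_{n+1}$.

## §3. Infinitesimal deformations.

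A dot will denote the derivative in $s$. The *shape* of $L_n$ consists of the relative positions of $c$ and $\partial G_n$ in $K_n$, together with the two rescaled diffeomorphisms $A_n^\pm$.

Let $Z_n$ be the $C^2$ norm of the velocity of these diffeomorphisms. Let $Y_n$ be the sum of $Z_n$ and the speeds of the relative positions of $c$, $\partial G_n$ and $m_n$. By §2,
$$Y_0\le C,\qquad Y_{n+1}\le CY_n. \tag{1}$$

*In §§3–5 we start from an arbitrary level between $n_0$ and $N-1$, and relabel it as $0$.* Thus $L=L_0$ has positive Schwarzian, and we normalize $K=K_0=[0,1]$ for all $s$. Write $G=G_0$. Towers and pieces now refer to this gap map, and Lemmas 3 and 4 hold with the same constants.

Let $P$ be the finite set consisting of $0$, $1$ and the iterates of $\partial G\cup\{m_0\}$ up to $\partial G_N\cup\{c\}$. The velocity $v$ of its points satisfies
$$v(Lx)=L'(x)\,(v(x)-\dot c)+\psi(Lx) \tag{2}$$
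for $x\in P\setminus\overline{G_N}$. Here $\psi=\dot A^\pm\circ(A^\pm)^{-1}$ has $C^2$ norm $O(Y_0)$ and vanishes at $0$ and $1$.

Given an integer $r$, let $P_n$ be the set of endpoints of the pieces of level $\min(n+r,N)$ in $K_n$. Put
$$\delta_n=\mathop{\rm osc}_{x\in P_n}\frac{v(x)-\dot c}{x-c}.$$
The relative positions in $K_n$ of $c$ and of the points of $P_n$ have speed at most $2\delta_n$. These finitely many points control the whole shape.

**Lemma 5.** *For a suitable fixed $r$,*
$$\sum_{n=0}^N\frac{Y_n^2}{n+1}\le CY_0^2+C\sum_{n=0}^N\frac{\delta_n^2}{n+1}.$$

**Proof.** Normalize $K_n$ to unit size, and let $v$, $\psi$ refer to $L_n$. Then $\|\psi''\|\le C(Z_n+\delta_n)$. For a floor $I\subset K_n$ of level $n+r$, let $v_I$ be the affine interpolant of $v|\partial I$.

The velocity of the rescaled map $I\to L_nI$ is obtained by rescaling the field
$$\psi+(L_n)_*(v_I-\dot c)-v_{L_nI}.$$
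This field vanishes at both ends of $L_nI$. So its rescaled $C^2$ norm is at most $C|L_nI|Z_n+C_r\delta_n$. The same holds for the diffeomorphic part of $L_n$ on the bases $K_{n+r}^\pm$, because the root takes a linear field vanishing at $c$ to a linear field.

Summing along the towers with the help of Lemma 3, we get
$$Z_{n+r}\le C\theta^rZ_n+C_r\delta_n.$$
Fix $r$ so that $C\theta^r\le1/2$.

Next, let $\mu_n$ be the speed of the relative position of $m_n$ in $G_n$, measured in the hyperbolic metric of $G_n$. The rescaled map $G_n\to G_{n+1}$ has bounded distortion and Schwarzian bounded below by a positive constant, and $m_n$ is well inside $G_n$. So this map contracts the hyperbolic metric at $m_n$ by a definite factor, and
$$\mu_{n+1}\le\theta\mu_n+C(Z_n+\delta_n).$$
Since $Y_n\le C(Z_n+\mu_n+\delta_n)$, we obtain
$$Y_n\le C\theta^nY_0+C\sum_{k\le n}\theta^{n-k}\delta_k.$$
The Cauchy–Schwarz inequality finishes the proof. ∎

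## §4. Pull-back by the pure power.

For a vector field $V$ on $\mathbf R$ put
$$E(V)=\mathcal D(V'),\qquad \mathcal D(w)=\frac1{2\pi}\iint\frac{|w(x)-w(x')|^2}{|x-x'|^2}\,dx\,dx'.$$
Recall that $\mathcal D(w)$ is the Dirichlet integral of the harmonic extension of $w$ to the upper half-plane.

Let $V$ have compact support and finite energy $E(V)$. Assume that the functions
$$u_\pm(t)=\frac{V(c\pm e^t)-V(c)}{\pm e^t}$$
are bounded. The two branches of $y=|x-c|^\alpha$ carry $V-V(c)$ to the fields
$$X^\pm(y)=\alpha y\,u_\pm(\ell\log y),\qquad y>0.$$
We continue each of them to its own copy of $\mathbf R$ by
$$X^\pm(-e^\tau)=-e^\tau\zeta_\pm(\tau),\qquad \zeta_\pm(\tau)=\alpha\int\frac{u_\pm(\ell(\tau-\sigma))}{2\pi\cosh(\sigma/2)}\,d\sigma. \tag{3}$$
The kernel is positive and has integral $1$. Its Fourier multiplier is $1/\cosh\pi\xi$.

**Lemma 6.** *There is $\kappa=\kappa(\ell)>0$ such that*
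$$E(X^+)+E(X^-)\le E(V)-\kappa\,\Gamma(V),$$
*where*
$$\Gamma(V)=\int\frac{\xi^2}{1+|\xi|}\left(|\hat u_+|^2+|\hat u_-|^2\right)d\xi+\int|u_+-u_-|^2dt.$$

**Proof.** The logarithm maps the half-plane onto a strip of width $\pi$, where $V'$ has boundary values $u_\pm+u_\pm'$. Separation of variables gives
$$E(V)=\int(1+\xi^2)\left[\xi\tanh\frac{\pi\xi}2\left(|\hat u_+|^2+|\hat u_-|^2\right)+\frac{\xi}{\sinh\pi\xi}\,|\hat u_+-\hat u_-|^2\right]d\xi.$$
Here $|\xi\hat u|$ is understood as $|\widehat{u'}|$. When $\hat u_-=\hat u_+/\cosh\pi\xi$, the bracket equals $\xi\tanh(\pi\xi)|\hat u_+|^2$. Applying this to $X^\pm$ and rescaling the frequency, we find
$$E(X^\pm)=\int(\alpha^2+\xi^2)\,\xi\tanh(\ell\pi\xi)\,|\hat u_\pm|^2d\xi.$$

We claim that for $\xi>0$,
$$(\alpha^2+\xi^2)\tanh(\ell\pi\xi)<(1+\xi^2)\tanh(\pi\xi/2). \tag{4}$$
With $x=\ell\xi$, the left side is $\xi^2(1+x^{-2})\tanh\pi x$. Its logarithmic derivative with respect to $\log x$ is
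$$\frac{2\pi x}{\sinh2\pi x}-\frac2{1+x^2}<0.$$
So it decreases in $\ell$, and it is enough to take $\ell=2$. Put $T=\tanh(\pi\xi/2)$. Since $\tanh2\pi\xi=4T(1+T^2)/(1+6T^2+T^4)$, inequality (4) becomes
$$\xi^2(3+T^2)(1-T^2)<T^2(5+T^2).$$
This holds because $T^2/(1-T^2)=\sinh^2(\pi\xi/2)>\xi^2$.

The difference between the two sides of (4) is asymptotic to $\pi(\tfrac12-\alpha)\xi$ at zero, and tends to $1-\alpha^2$ at infinity. This yields the first term of $\Gamma$. That term also bounds the part of $\int|\hat u_+-\hat u_-|^2$ over $|\xi|\ge1$. The part over $|\xi|\le1$ is supplied by the last term in the formula for $E(V)$. ∎

## §5. Pull-back argument.

We are going to extend $v$ from $P$ to a field $V$ with bounded $\Gamma(V)$. Let $\lambda>1$ be close to $1$, as specified below. All estimates are homogeneous in the velocity, so we may assume that
$$Y_n\le\lambda^n,\qquad 0\le n\le N. \tag{5}$$
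Let $i(x)$ be the largest $n\le N$ with $x\in K_n$, and let $i(x)=0$ outside $K$.

For $J=(a,b)$ put $\rho_J(x)=(x-a)(b-x)/(b-a)$. Call $|w|/\rho_J$ the *size* of a field $w$ in $J$. By the real Schwarz lemma, a diffeomorphism $F$ of $J$ into another interval with $SF\ge0$ does not increase sizes. It also satisfies $|F''/F'|\le2/\rho_J$, so that
$$|(F_*w)'\circ F|\le|w'|+2|w|/\rho_J. \tag{6}$$

On the last level, $L_N$ maps $K_N^\pm$ into $K_N^\mp$. Call this a *turn*. A turn reduces sizes by a definite factor: near $c$ the factor is close to $\alpha$, and away from $c$ the inclusion of the image is a definite contraction. Two turns map $K_N^\pm$ well inside itself, so $|L_N^jK_N|\le C\theta^j|K_N|$. Thus every point of $K$, except for one periodic orbit, comes from $\overline G$ under an iterate of $L$.

**A Lipschitz-like extension.** Define $v^*$ on $G$ by affine interpolation of $v$ on the two sides of $m_0$. Spread it over $K$ by equation (2). Then $v^*=v$ on $P$.

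**Lemma 7.** *We have $|v^*(x)-\dot c|\le C\lambda^{i(x)}|x-c|$ and $\|(v^*)'\|_{L^2}\le C$.*

**Proof.** Put $z=v^*-\dot c$. By the chain rule,
$$z(L_nx)=L_n'(x)z(x)+\psi_n(L_nx), \tag{7}$$
where $\psi_n+\dot c$ is the velocity of $L_n$ at fixed $x-c$. The speed of $\log|K_n|$ is at most $C\sum_{k<n}Y_k$. Hence the field $\psi_n$, with $K_n$ rescaled to unit size, has $C^2$ norm $O(\lambda^n)$. Differentiating (7) gives
$$|z'(L_nx)-z'(x)|\le C\,\frac{|z(x)|}{|x-c|}+C\lambda^n. \tag{8}$$

Consider first the gaps $G_n$. Subtract from $z$ its affine interpolant at $\partial G_n$, and let $H_n$ be the maximal size of the remainder in $G_n$. By (7), $H_{n+1}\le H_n+C\lambda^n$. So $|z|\le C\lambda^n|K_n|$ on $G_n$, and then (8) gives $|z'|\le C\lambda^n$ there. Since $z(c)=0$, the first assertion holds on all the $G_n$, including $G_N$.

On $K_N^\pm$ subtract the affine interpolant at $\partial K_N^\pm$. The remainder has size $O(\lambda^N)$ at the points of $G_N$. A turn multiplies the size by at most $\theta$ and adds $O(\lambda^N)$. So the first assertion holds on $K_N$.

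Any other point $x=x_0$ equals $L_{i(x_0)}(x_1)$ with $i(x_1)>i(x_0)$. Repeat this until a point of some $G_n$ or of $K_N$ is reached. The iterate taking $x_j$ to $x$ maps one of the intervals $K^\pm_{i(x_j)}$ onto a floor. By Lemma 3, its derivative $D_j$ at $x_j$ satisfies
$$D_j\,|x_j-c|\le C\theta^{\,i(x_j)-i(x)}|K_{i(x)}|.$$
Iterating (7), we get
$$|z(x)|\le C|K_{i(x)}|\sum_{n\ge i(x)}\theta^{\,n-i(x)}\lambda^n.$$
This proves the first assertion if $\lambda\theta<1$.

Finally, sum (8) along the same chain. It gives $|z'(x)|\le C\lambda^n$ if the chain ends in $G_n$. It gives $|z'(x)|\le C(1+j)\lambda^N$ if the chain ends at a point obtained from $G_N$ by $j$ turns. The corresponding sets of points $x$ have measure $O(\theta^n)$ and $O(\theta^{N+j})$. So $z'$ is bounded in $L^2$ if $\lambda^2\theta<1$. ∎

**Extensions of finite energy.** The field $v^*$ has corners, so we cannot apply Lemma 6 to it. We use it only for comparison.

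Extend $A^\pm$ to diffeomorphisms of $\mathbf R$ with uniform $C^3$ bounds. Extend $\psi$ to a function with bounded support and bounded $C^2$ norm, such that $\psi(m_0)=v(m_0)$. Take a small $\eta>0$. Let $\chi^\pm$ be cutoff functions equal to $1$ on $[0,|K^\pm|^\alpha]$ and supported in the $\eta$-neighborhood of this interval, such that both $\chi^\pm$ and $\sqrt{1-(\chi^\pm)^2}$ are smooth. With $X^\pm$ as in §4, define
$$\mathcal TV=A^+_*(\chi^+X^+)+A^-_*(\chi^-X^-)+\psi.$$
For small $\eta$ the first two terms are supported on opposite sides of $m_0$, at a definite distance from it. By (2), if $V=v$ on $P$, then $\mathcal TV=v$ on $P$.

Start with any smooth compactly supported extension $V_0$ of $v$. Put $V_k=\mathcal T^kV_0$ and
$$S_k=\sup_{x\ne c}\ \lambda^{-i(x)}\frac{|V_k(x)-\dot c|}{|x-c|}.$$

**Lemma 8.** *For suitable $\eta$ and $\lambda$, we have $S_k\le C$ and $\|V_k'\|_{L^2}\le C$ for all sufficiently large $k$.*

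**Proof.** For $d>0$ let $\nu(d)$ be the largest $n\le N$ with $|K_n|\ge d^\ell$, or $0$ if there is none. Then $i(c\pm d^\ell)=\nu(d)+O(1)$. Changing $\log d$ by $\sigma$ changes $\nu$ by $O(1+|\sigma|)$. The kernel in (3) has integral $1$ and exponential tails, and $\alpha<1/2$. So, for $\lambda$ close to $1$, the functions $\zeta_\pm$ of $V_k$ satisfy
$$|\zeta_\pm(\log d)|,\ |\zeta'_\pm(\log d)|\le\tfrac23S_k\lambda^{\nu(d)}. \tag{9}$$
In particular, outside $K$ we have $|V_{k+1}-\dot c|/|x-c|\le C\sqrt\eta\,S_k+C$. We choose $\eta$ so that the coefficient of $S_k$ is at most $1/2$.

On $K$ consider $w_k=V_k-v^*$. It vanishes on $P$, and $w_{k+1}=L_*w_k$ outside $G$. We measure sizes in the components of $K\setminus P$, and write $\rho$ for the corresponding function. Each component is mapped by $L$ into a component, so $L_*$ does not increase sizes.

On $G$, for $k\ge2$, the field $w_k$ is a sum of two terms. One has bounded Lipschitz constant and vanishes on $\partial G\cup\{m_0\}$. The other is the continuation (3) for $V_{k-2}$, cut off and carried to an $O(\eta)$-neighborhood of $\partial G$ by maps with distortion $1+O(\eta)$. Hence, by (9), at a point $x_0\in G$ at distance $d$ from $\partial G$,
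$$|w_k|/\rho\le\tfrac34S_{k-2}\lambda^{\nu(d)}+C,\qquad |w_k'|\le C(S_{k-2}+1)\lambda^{\nu(d)}. \tag{10}$$

Let $x=L^jx_0$ and $\nu=\nu(d)$. We claim that there is a piece $I$ of level $\nu-O(1)$ which either contains $x$, or is adjacent to the gap containing $x$ and lies within distance $C|I|$ of $x$.

This is trivial for bounded $\nu$. Otherwise let $I_0$ be the piece of level $\nu$ adjacent to $G$ at the end nearest to $x_0$. It is a second floor, so $|I_0|\asymp|K_\nu|^\alpha\ge d$. While $I_0$ climbs its tower, the Koebe principle applies to the convex hull of $I_0$ and $x_0$, as in Lemma 3. In that case take $I=L^jI_0$. For larger $j$, the set $L^jG$ is not among the gaps separating the pieces of level $\nu-O(1)$, so $x$ lies in such a piece. This proves the claim.

By the claim and Lemma 3(a), the points $x$ with a given $\nu$ form a set of measure $O(\theta^\nu)$. Also, since $c\in P$,
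$$\frac{\rho(x)}{|x-c|}\le\min\left(1,\,C\theta^{\,\nu-i(x)}\right),$$
with constants independent of $\lambda$. Together with (10), for $\lambda$ close to $1$ and $j\le k-2$, this gives
$$\lambda^{-i(x)}\frac{|w_k(x)|}{|x-c|}\le\tfrac78S_{k-j-2}+C. \tag{11}$$

At the remaining points, $w_k=L_*^{k-1}w_1$. Because of the turns, this term tends to zero in size as $k\to\infty$. For the same reason the left side of (11) is at most $\epsilon_j(S_{k-j-2}+1)$, where $\epsilon_j\to0$. These two rates may depend on $N$ and $V_0$.

With Lemma 7, it follows first that $S_k$ is a bounded sequence, and then that
$$\limsup S_k\le\tfrac78\limsup S_k+C.$$
This proves the first bound.

By (6) and (10), $|w_k'(x)|\le C(S_{k-j-2}+1)\lambda^\nu$, and the function $\lambda^\nu$ is bounded in $L^2$. The points with large $j$ lie in $L^jK$, whose measure tends to zero exponentially. The derivative of $L_*^{k-1}w_1$ grows at most linearly with the number of turns, so it tends to zero in $L^2$. Hence $\limsup\|w_k'\|_{L^2}\le C$. Lemma 7 on $K$, and (9) outside $K$, give the second bound. ∎

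**Lemma 9.** *There are arbitrarily large $k$ with $\Gamma(V_k)\le C$.*

**Proof.** Let $k$ be large, and let $X$ be one of the fields $X^\pm$ of $V_k$. By Lemma 8 and (9),
$$\int\frac{|X'|^2}{1+y^2}\,dy\le C.$$
Here on $[0,|K^\pm|^\alpha]$ we use $A^\pm_*X=V_{k+1}-\psi$. We check that each operation in the definition of $\mathcal T$ adds only $O(1)$ to the energy.

*Cutting off.* Put $w=X'$ and $\tilde\chi=\sqrt{1-\chi^2}$. Then $\mathcal D(\chi w)+\mathcal D(\tilde\chi w)-\mathcal D(w)$ equals
$$\frac1{2\pi}\iint w(y)w(y')\,\frac{|\chi(y)-\chi(y')|^2+|\tilde\chi(y)-\tilde\chi(y')|^2}{|y-y'|^2}\,dy\,dy'.$$
The kernel is $O\big((1+y^2)^{-1}(1+y'^2)^{-1}\big)$, so this integral is bounded.

*Adding smoother terms.* We have $|\mathcal D(w,w_1)|\le\|w\|_{L^2}\|w_1'\|_{L^2}$. So adding a function bounded in $H^1$ to one bounded in $L^2$ changes $\mathcal D$ by $O(1)$. This covers the term $\chi'X$ in $(\chi X)'$, the term $\psi'$, and the last term in
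$$(A_*(\chi X))'\circ A=(\chi X)'+(A''/A')\chi X.$$

*Changing the variable.* Composition with $A^{-1}$ changes the kernel of $\mathcal D$ by
$$\frac{A'(y)A'(y')}{(A(y)-A(y'))^2}-\frac1{(y-y')^2}=O\left(\frac1{1+|y-y'|^2}\right),$$
since $A$ is $C^3$. The resulting error is bounded by a constant times the squared $L^2$ norm.

*Adding the two branches.* Their supports are a definite distance apart, so the cross term is bounded by their $L^2$ norms.

The same estimates, with constants depending on $k$, show that every $E(V_k)$ is finite. For large $k$, Lemma 6 now gives
$$E(V_{k+1})\le E(V_k)-\kappa\,\Gamma(V_k)+C.$$
Since $E\ge0$, we conclude that $\liminf\Gamma(V_k)\le C/\kappa$. ∎

**Proposition 10.** $\displaystyle\sum_{n=0}^N\frac{Y_n^2}{n+1}\le CY_0^2$.

**Proof.** Assume (5), and take $V=V_k$ satisfying Lemmas 8 and 9. For $x\in P_n$, the number $\log|x-c|$ belongs to the window
$$W_n=[\log|K_n|-C,\ \log|K_n|].$$
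These windows have bounded overlap. Put
$$\gamma_n^2=\sum_\pm\iint_{W_n\times W_n}\frac{|u_\pm(t)-u_\pm(t')|^2}{|t-t'|^2}\,dt\,dt'+\int_{W_n}|u_+-u_-|^2dt.$$
By Plancherel's theorem, $\sum\gamma_n^2\le C\,\Gamma(V)\le C$. Since $u_\pm'(t)=V'(c\pm e^t)-u_\pm(t)$, Lemma 8 gives the crude bound $\int_{W_n}|u_\pm'|^2\le C_1^{n+1}$.

Expand $u_\pm$ in a cosine series on $W_n$, and split the series at a frequency $\Lambda\ge2$. The Cauchy–Schwarz inequality shows that the squared deviation of $u_\pm$ from its mean is at most
$$C\gamma_n^2\log\Lambda+C\,C_1^{n+1}/\Lambda.$$
The two means differ by $O(\gamma_n)$. Choosing $\Lambda=(2C_1)^{n+1}$, and recalling that $V=v$ on $P$, we obtain
$$\delta_n^2\le C(n+1)\gamma_n^2+C2^{-n}.$$
Apply Lemma 5 and remove the normalization (5):
$$\sum\frac{Y_n^2}{n+1}\le C\max_n\lambda^{-2n}Y_n^2.$$
If the maximum is non-zero and is attained at $n$, this inequality forces $\lambda^{2n}\le C(n+1)$. So $n$ is bounded, and by (1) the maximum is $O(Y_0^2)$. ∎

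## §6. Convergence of renormalizations and rigidity.

We return to the original numbering of the levels. Let $f$ and $g$ be flat maps of the same exponent $\ell>2$, with the same irrational rotation number of bounded type. Lemmas 3 and 4, apart from the statement about $m_n$, hold for them by passing to the limit.

**Theorem I.** *The shapes of the $n$-th renormalizations of $f$ and $g$ are $O(\theta^n)$-close, the diffeomorphic parts being compared in $C^2$.*

**Proof.** Proposition 10 applies from any level $n\ge n_0$, with the same constant. The harmonic series diverges. So there is $k_0$ such that, whenever $n+k_0\le N$, some $k\in[1,k_0]$ satisfies $Y_{n+k}\le Y_n/2$. Together with (1) this gives $Y_n\le C\theta^n$, uniformly in $s$ and $q$. Integrate over $s\in[0,1]$, and let $q\to\infty$ with $n$ fixed. ∎

**Corollary 11.** *If the rotation number is a quadratic irrational, the shapes of the renormalizations converge exponentially to a cycle which depends only on $\ell$ and the rotation number.*

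**Proof.** The sequence of steps is eventually periodic, say with period $k$. Every gap map comes from a flat map: join the ends of $K$ by an arc $U$, and extend $L^{-1}$ by a $C^3$ diffeomorphism from $G$ onto $\operatorname{int}U$. Apply Theorem I to the flat maps obtained in this way from $L_n$ and $L_{n+k}$, for one large $n$. It shows that the shapes converge along each residue class modulo $k$. By Theorem I again, the limit does not depend on the map. ∎

**Theorem II.** *For some $\gamma>0$ there is a $C^{1+\gamma}$ diffeomorphism $h$ of the circle such that $h(\Omega_f)=\Omega_g$ and $h\circ f=g\circ h$ on $\Omega_f$.*

**Proof.** Matching the pieces of $f$ and $g$ defines the conjugacy $h:\Omega_f\to\Omega_g$. Let $I=L^jK_n^\pm$ be a piece which is split at the next step. We claim that the proportions of its three parts differ for $f$ and $g$ by $O(\theta^n)$.

Follow $I$ backwards to its successive first entries into deeper intervals $K_i$. This gives a decomposition
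$$L^j=L_{i_1}\circ\dots\circ L_{i_t}\ \text{ on }K_n^\pm,\qquad i_1<\dots<i_t\le n.$$
Take a small $\epsilon>0$ and put $k=\lfloor(1-\epsilon)n\rfloor$.

On $K_{i'}\setminus K_{i'+1}$, where $i'\ge i$, the derivative of $L_i$ is at most $C^{1+i'-i}$. So the factors with index at least $k$ amplify errors by at most $C^{\epsilon n+1}$ altogether. All the intervals involved have length at least $C^{-\epsilon n-1}|K_k|$. By Theorem I, the configurations produced by these factors for $f$ and $g$ agree up to a relative error $O(C^{\epsilon n}\theta^k)$.

The remaining factors, if any, map one of the intervals $K_k^\pm$ onto a floor of level $k$. This map is the root followed by a diffeomorphism which, by Lemma 3, is affine up to $O(\theta^{\epsilon n})$ on the preimage of $I$. For small $\epsilon$ both errors are exponentially small, which proves the claim.

For a piece or a gap $J$ of $f$, let $\Delta(J)$ be the length of its counterpart for $g$ divided by $|J|$. The proportions above are bounded below. So passing from a piece of level $n$ to any of its three parts changes $\log\Delta$ by $O(\theta^n)$.

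Pieces and gaps of level $n$ have length at least $C^{-n-1}$. Hence, along nested pieces, $\Delta$ converges to a positive $\gamma$-Hölder function $D$ on $\Omega_f$. Moreover $\Delta(J)=D(x)+O(|J|^\gamma)$ for every gap $J$ and $x\in\partial J$.

We can therefore extend $D$ over each gap $J$ as a positive function with mean $\Delta(J)$ and uniformly bounded Hölder constant. Both Cantor sets have measure zero by Lemma 3(a). So a primitive of $D$ extends $h$ to the required diffeomorphism. ∎

In particular, the Hausdorff dimension of $\Omega_f$ depends only on $\ell$ and the rotation number.
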